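\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}

\newcommand{\mni}{\medskip\noindent}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title[$R$-equivalence on Fano complete intersections]
{$R$-equivalence on Fano complete intersections over strictly henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

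\begin{abstract}
Lang proved that a Fano complete intersection over a complete discretely
valued field with algebraically closed residue field has a rational point.
We prove that if it is smooth and separably rationally connected, then any
two rational points lie on a rational curve defined over the field. There is
no hypothesis on the reduction or on the residue characteristic. In
particular, $R$-equivalence is trivial on every smooth Fano hypersurface
over the maximal unramified extension of $\QQ_p$. One step of the proof is a
converse to Hassett's criterion for the local condition of Roth and Starr.
\end{abstract}

\maketitle

\section{Statement of results} \label{sec-intro}

\mni
\textbf{Scope.} Roth and Starr \cite{RS} reduce the weak approximation
conjecture of Hassett and Tschinkel \cite{HT} to a local deformation
problem. Hassett's criterion \cite[Proposition 1.9]{RS} solves that problem
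for $R$-equivalent formal sections. Weak approximation has recently been
obtained without this hypothesis: see \cite{Wu}, which builds on \cite{DGX},
and the work of Starr and Tian announced in \cite[Remark 2.3]{CaoTian}.
Whether the hypothesis always holds is a case of a question of
Colliot-Th\'el\`ene: is $R$-equivalence trivial on separably rationally
connected varieties over $C_1$ fields? See \cite[\S 10]{CT} and
\cite[Question 1.20]{Wit}. The question also makes sense in mixed
characteristic, where there is no global curve on which to deform sections.
This article answers it for Fano weighted complete intersections over
henselian discretely valued fields with algebraically closed residue field.
It does not answer it for all separably rationally connected varieties.

\begin{notat} \label{notat-field}
Let $L$ be a henselian discretely valued field with valuation ring $\OO$,
uniformizer $\pi$ and algebraically closed residue field $k$. Let $p$ be the
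characteristic exponent of $k$. The main examples are $\QQ_p^{\mathrm{nr}}$
and $k((t))$.
\end{notat}

\mni
Recall that $R$-equivalence on the rational points of a projective variety
$X$ is generated by $f(0)\sim f(\infty)$, for morphisms $f:\PP^1\to X$
defined over the ground field. Such an $f$ is \emph{very free} if $f^*T_X$
is ample. A smooth, projective, geometrically connected variety is
\emph{separably rationally connected} if it has a very free curve over an
algebraic closure.

\begin{defn} \label{defn-wci}
Give the variables $x_0,\dots,x_N$ positive integer weights $w_0,\dots,w_N$.
Let $F_1,\dots,F_c$, with $c<N$, be weighted homogeneous polynomials over
$L$ of degrees $d_1,\dots,d_c$, and let $Z\subset\mathbb{A}^{N+1}_L$ be
their zero scheme. Assume that their Jacobian matrix has rank $c$ along
$Z\setminus\{0\}$ and that $\Gm$ acts freely on $Z\setminus\{0\}$. Then
$X=(Z\setminus\{0\})/\Gm$ is a \emph{smooth weighted complete intersection}.
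It is \emph{Fano} if
$$
d_1+\dots+d_c<w_0+\dots+w_N.
$$
\end{defn}

\mni
When all weights are $1$, these are the smooth complete intersections in
$\PP^N$ with $\sum d_i\leq N$. If $L$ has characteristic $0$, every smooth
Fano variety over $L$ is separably rationally connected, \cite{Cam},
\cite{KMM}.

\begin{thm} \label{thm-main}
Let $X$ be a smooth Fano weighted complete intersection over $L$. If $L$ has
positive characteristic, assume that $X$ is separably rationally connected.
Then $X(L)$ consists of exactly one $R$-equivalence class.
\end{thm}

\begin{rmk} \label{rmk-earlier}
The degree bound is that of Lang's theorem \cite{Lang}, and plane cubics
show that it cannot be improved. The closest earlier results known to us are
the following. Pirutka \cite{Pir} treats complete intersections over
$\mathbb{C}((t))$ and over function fields of complex curves in the range
$\sum d_i^2\leq N+1$ of rational simple connectedness. Madore \cite{Mad}
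treats cubic hypersurfaces of dimension at least $4$ over $C_1$ fields.
Koll\'ar \cite{K04} treats varieties whose reduction is smooth and separably
rationally connected. For zero-cycles on rationally connected varieties over
$\mathbb{C}((t))$, see \cite{Tian}. The main content of Theorem
\ref{thm-main} is the case of positive residue characteristic, where the
monodromy may be wild and no regular model is known to exist.
\end{rmk}

\begin{cor} \label{cor-chow}
Let $X$ be as in Theorem \ref{thm-main}, but defined over any algebraic
extension $L'$ of $L$, for example over $\QQ_p^{\mathrm{ab}}$. Every finite
subset of $X(L')$ is contained in $f(\PP^1(L'))$ for some very free
$L'$-morphism $f:\PP^1\to X$, and the degree map
$\mathrm{CH}_0(X)\to\mathbb{Z}$ is an isomorphism. This applies to all del
Pezzo surfaces of degree at most $4$, in every characteristic.
\end{cor}

\begin{cor} \label{cor-local}
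Let $X$ be as in Theorem \ref{thm-main}, but defined over a nonarchimedean
local field $K$. Then all points of $X(K)$ become $R$-equivalent over a
single finite unramified extension of $K$.
\end{cor}

\mni
The geometric half of the proof holds for all separably rationally connected
varieties. Suppose that $L$ is complete. Put $A=\OO[[u]]$, and let $\EE$ be
the completion of the field $\bigcup_n\Frac\OO[[u^{1/p^n}]]$ for the
$\pi$-adic valuation. If $X$ is projective over $L$, every point
$z\in X(\Frac A)$ has a value $z(0)\in X(L)$ along the divisor $u=0$.

\begin{thm} \label{thm-spec}
Assume that $L$ is complete. Let $X$ be a smooth, projective, separably
rationally connected $L$-variety, let $y\in X(L)$, and let
$z\in X(\Frac A)$. If $z$ is $R$-equivalent to $y$ over $\EE$, then $z(0)$
is $R$-equivalent to $y$ over $L$.
\end{thm}

\mni
The point $z$ need not extend over the closed point of $\Spec A$. Thus the
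theorem covers families of formal sections which acquire vertical components
in the limit.

\begin{cor} \label{cor-converse}
Let $\mathcal{X}\to B$ be a flat projective morphism to a smooth $k$-curve,
with smooth, separably rationally connected generic fiber. For every
$b\in B(k)$ there is an integer $M$ with the following property. Let $s$ be
a section, let $y$ be a formal section at $b$, and let $E=n\cdot b$ with
$n\geq M$. Suppose that a comb-like curve with handle $s$ deforms formally
locally to section curves agreeing with $y|_E$, in the sense of
\cite[Definition 1.4]{RS}. Then $s$ and $y$ are $R$-equivalent over the
completion of $k(B)$ at $b$.
\end{cor}

\begin{rmk} \label{rmk-method}
Here is the plan for Theorem \ref{thm-main}. The solutions of the equations
$F_i$ modulo a large power of $\pi$ form a $k$-variety. Those close to a
multiple of a given point $y$ sweep out a cone, whose closure contains the
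origin. Any other point $x$ reduces to the origin once it is multiplied by a
high power of $\pi$. We then raise the precision much further. Krull's
theorem produces a large family of solutions which passes through the
rescaled $x$ and lies over the cone, and a dimension count shows that its
generic member is divisible only by a bounded power of $\pi$. Two
applications of Theorem \ref{thm-spec} connect $y$ to this generic member,
and this generic member to $x$.

\mni
Counting $\pi$-adic digits is the method of Lang \cite{Lang} and Greenberg
\cite{Gre}. Comparing Krull's lower bound with an upper bound for the
degenerate strata is familiar from jet schemes \cite{Mus} and from spaces of
rational curves \cite{HRS}. The gluing in Section \ref{sec-discs} is a
nonlinear patching argument in the spirit of \cite{HHK} and \cite{Meh}.
Degenerations in which a marked value or jet stays constant are central to
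\cite{RS} and \cite{XX}.
\end{rmk}


\section{Complements to a theorem of Koll\'ar} \label{sec-K}

\mni
For a smooth, projective, separably rationally connected variety $X$, let
$H\subset\mathrm{Hom}(\PP^1,X)$ be the open subscheme of very free curves.
Evaluation at $0$ and $\infty$ is a smooth morphism
$$
\ev=(\ev_0,\ev_\infty):H\to X\times X,
$$
by \cite[II.3.5]{K96}. A field which is henselian for a nontrivial valuation
is large, so Koll\'ar's theorem on large fields takes the following form.

\begin{thm}[{\cite[Theorem 1.4]{K99}, \cite[Theorem 23]{K04}}] \label{thm-K}
Let $X$ be defined over a field $K$ which is henselian for a nontrivial
valuation. Every finite subset of an $R$-equivalence class in $X(K)$ is
contained in $f(\PP^1(K))$ for some $f\in H(K)$.
\end{thm}

\mni
After composing $f$ with an endomorphism of $\PP^1$, we see that $x,y\in
X(K)$ are $R$-equivalent if and only if the smooth $K$-scheme
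$\ev^{-1}(x,y)$ has a $K$-point.

\begin{notat} \label{notat-digits}
From here to the end of Section \ref{sec-discs}, the field $L$ is complete
and $X\subset\PP^m_L$ is smooth and separably rationally connected. Let $R$
be a perfect $k$-algebra; when $p=1$ this means a reduced $k$-algebra. Put
$\OO_R=\OO\otimes_{W(k)}W(R)$ in mixed characteristic. In equal
characteristic, identify $\OO$ with $k[[\pi]]$ and put $\OO_R=R[[\pi]]$.
Every element of $\OO_R$ is uniquely a sum $\sum_{n\geq0}[a_n]\pi^n$, where
$[\ ]$ denotes the multiplicative lift. We call the $a_n\in R$ its
\emph{digits}.

\mni
If $R=\Omega$ is a field, put $L_\Omega=\OO_\Omega[1/\pi]$, with valuation
$\ord$. The order of a vector is the least order of its coordinates. A
vector of order $0$ is \emph{primitive}.
\end{notat}

\begin{lem} \label{lem-descent}
\begin{enumerate}
\item[(i)] Let $K$ be a henselian discretely valued field. Two $K$-points of
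a smooth, projective, separably rationally connected $K$-variety which are
$R$-equivalent over $\widehat K$ are $R$-equivalent over $K$.
\item[(ii)] Let $\Omega$ be an algebraically closed extension of $k$. Two
points of $X(L)$ which are $R$-equivalent over $L_\Omega$ are $R$-equivalent
over $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Call the points $x$ and $y$. A smooth $K$-scheme with a $\widehat K$-point
has a $K$-point, \cite[3.6, Corollary 10]{BLR}. Applied to $\ev^{-1}(x,y)$,
this proves (i).

\mni
For (ii), take an affine open subset of $\ev^{-1}(x,y)$ with an
$L_\Omega$-point. After rescaling the coordinates, it has an affine
$\OO$-model $Y$ of finite type with an $\OO_\Omega$-point. For every $n$,
the equations of $Y$ modulo $\pi^n$ define a closed subset of the affine
$k$-space of digits. This subset has an $\Omega$-point, hence a $k$-point.
So $Y(\OO/\pi^n)$ is nonempty for all $n$, and $Y(\OO)$ is nonempty by
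Greenberg's theorem \cite{Gre}.
\end{proof}

\begin{lem} \label{lem-uniform}
There is an integer $M\geq1$ with the following property. Over every
henselian valued extension $K$ of $L$, any two points of $X(K)$ which have
primitive coordinate vectors congruent modulo $\pi^M$ are $R$-equivalent.
\end{lem}

\begin{proof}
Otherwise, for every $n$ there are a field $K_n$ and inequivalent points
$x_n,x_n'\in X(K_n)$ which are congruent modulo $\pi^n$. Form a nonprincipal
ultraproduct $K^*$, with henselian valuation ring $\OO^*$ and points $x,x'$.
The ring $V=\OO^*[1/\pi]$ is a valuation ring containing $L$, with maximal
ideal $\bigcap_n\pi^n\OO^*$. Both $V$ and the nontrivial valuation induced
on its residue field are henselian, \cite[Corollary 4.1.4]{EP}.

\mni
The points $x,x'\in X(V)$ have the same reduction $\bar x$. By Theorem
\ref{thm-K}, $\ev^{-1}(\bar x,\bar x)$ has a point over the residue field of
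$V$. As $\ev$ is smooth, this lifts to a $V$-point of $\ev^{-1}(x,x')$. So a
rational curve of some degree $e$ joins $x$ to $x'$ over $K^*$. By
\L o\'s's theorem, a rational curve of degree $e$ joins $x_n$ to $x_n'$ over
$K_n$ for some $n$. This is a contradiction.
\end{proof}


\section{Approximate solutions} \label{sec-approx}

\mni
Fix $M$ as in Lemma \ref{lem-uniform}. Fix homogeneous generators
$G=(G_1,\dots,G_r)$, with coefficients in $\OO$, for the ideal of $X$ in
$\PP^m_L$. In this section $\Omega$ is any algebraically closed extension of
$k$, and $A_\Omega=\OO_\Omega[[u]]$. No constant depends on $\Omega$.

\begin{defn} \label{defn-rep}
A vector $z\in\OO_\Omega^{m+1}$ of finite order $j$ \emph{represents} a
point $x\in X(L_\Omega)$ if $\pi^{-j}z$ is congruent modulo $\pi^M$ to a
primitive coordinate vector of $x$. For $y\in X(L)$, write $z\approx y$ if
$z$ represents a point which is $R$-equivalent to $y$ over $L_\Omega$.
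\end{defn}

\mni
These conditions depend only on $z$ modulo $\pi^{j+M}$. By Lemma
\ref{lem-uniform}, all points represented by $z$ are $R$-equivalent.

\mni
We need to turn a family of approximate solutions of $G=0$ into a family of
exact solutions. Newton's method fails where the coordinates nearly have a
common zero. The next lemma shows that they then nearly have a common
factor.

\begin{lem} \label{lem-gcd}
Let $j\geq0$ and $e\geq1$. Let $I\subset A_\Omega$ be an ideal containing an
element $f$ with $\ord f(0)\leq j$. Then either $\pi^{j^3e}\in I$, or
$I\subset(g,\pi^e)$ for some nonunit $g\in A_\Omega$.
\end{lem}

\begin{proof}
First let $g$ be an irreducible distinguished polynomial of degree $n$, with
$b=\ord g(0)$ finite. We check that
\begin{equation} \label{eq-slope}
u^n\in(g,\pi)\qquad\text{and}\qquad\pi^{b^2}\in(g,u^n).
\end{equation}
The first is the definition of a distinguished polynomial. The Newton
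polygon of $g$ is a single segment, so the coefficient of $u^i$ has order at
least $b-ib/n$. For $i<n/b$ this order is therefore at least $b$. Hence $g$
is congruent to a unit times $\pi^b$ modulo $u^{\lceil n/b\rceil}$. So
$\pi^b\in(g,u^{\lceil n/b\rceil})$, and taking $b$-th powers gives the
second inclusion.

\mni
Now argue by induction on $j$. Choose $f\in I$ with $a=\ord f(0)$ minimal.
If $a=0$, then $I$ is the unit ideal; this covers $j=0$. If $a>0$ and
$I=(f)$, take $g=f$. In the remaining case, Krull's intersection theorem
gives a largest integer $\ell$ with $I\subset(f,u^\ell)$. Then $I$ contains
an element $u^\ell h$ with $h\notin(f,u)=(\pi^a,u)$. Thus
$\ord h(0)\leq j-1$.

\mni
By Weierstrass preparation, $f$ is a unit times a product of factors $g_i$,
each of which is $\pi$ or an irreducible distinguished polynomial. The
numbers $b_i=\ord g_i(0)$ have sum $a$. Suppose that some distinguished
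$g_i$ satisfies $e\deg g_i\leq\ell$. Then $u^\ell\in(g_i,\pi^e)$ by
\eqref{eq-slope}, so $I\subset(g_i,\pi^e)$ and we are done.

\mni
Otherwise \eqref{eq-slope} gives $\pi^{b_i^2e}\in(g_i,u^\ell)$ for every
distinguished $g_i$, and the same is obvious for $g_i=\pi$. Multiplying
these relations gives $\pi^{j^2e}\in(f,u^\ell)$. Therefore the ideal
$I'=(I:\pi^{j^2e})$ contains $h$. Apply the induction hypothesis to $I'$.
Since $I\subset I'$ and $(j-1)^3+j^2\leq j^3$, the lemma follows.
\end{proof}

\begin{prop} \label{prop-lift}
For all $j\geq0$ and $n\geq1$ there is an integer $P(j,n)$ with the
following property. Let $z\in A_\Omega^{m+1}$ satisfy $\ord z(0)\leq j$ and
$G(z)\equiv0 \pmod{\pi^{P(j,n)}}$. Then there is $\tilde z\in
A_\Omega^{m+1}$ with $G(\tilde z)=0$ and $\tilde z\equiv z\pmod{\pi^n}$.
\end{prop}

\begin{proof}
Let $\mathfrak{h}\subset\OO[x_0,\dots,x_m]$ be Elkik's Jacobian ideal of
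$G$. It cuts out the nonsmooth locus of the $\OO$-scheme $G=0$. The ring
$A_\Omega$ is $\pi$-adically complete and has no $\pi$-torsion, so
\cite[Lemme 1]{Elk} says the following. If $\pi^h\in\mathfrak{h}(z)$ and
$G(z)\equiv0\pmod{\pi^P}$ with $P>2h$, then $z$ is congruent modulo
$\pi^{P-h}$ to a zero of $G$.

\mni
The cone over $X$ is smooth away from its vertex. So there is $t\geq1$ with
$\pi^tx_\nu^t\in\mathfrak{h}+(G)$ for all $\nu$. Let $I$ be the ideal
generated by the coordinates of $z$. Suppose that $\pi^a\in I$, and put
$h=t+at(m+1)$. Then $\pi^h\in\mathfrak{h}(z)+(G(z))$. If
$G(z)\equiv0\pmod{\pi^P}$ with $P>2h+n$, it follows that
$\pi^h\in\mathfrak{h}(z)$, and Elkik's lemma provides $\tilde z$. With
$a=0$, this settles the case $j=0$.

\mni
Let $j>0$, let $\delta$ be the largest degree of the $G_i$, and put
$$
e=\max\{n,\ j+1,\ P(j-1,n)+\delta j\}.
$$
Choose $P(j,n)\geq e$ so large that the previous paragraph applies with
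$a=j^3e$. By Lemma \ref{lem-gcd}, it remains to treat the case where
$z\equiv gz'\pmod{\pi^e}$ with $g$ a nonunit. Since $e>j$, we have
$$
\ord g(0)+\ord z'(0)=\ord z(0)\leq j.
$$
Hence $\ord z'(0)\leq j-1$, and $\pi^{j+1}$ does not divide $g$. By
homogeneity, $\pi^e$ divides $g^{\deg G_i}G_i(z')$. As $\pi$ is prime in
$A_\Omega$, we get $G(z')\equiv0\pmod{\pi^{e-\delta j}}$. By induction, $z'$
is congruent modulo $\pi^n$ to a zero $\tilde z'$ of $G$. Take
$\tilde z=g\tilde z'$.
\end{proof}

\begin{notat} \label{notat-P0}
Put $P_0(j)=\max\{P(j,j+M),\ j+M\}$. Applying Proposition \ref{prop-lift} to
constant vectors, we see that every $z\in\OO_\Omega^{m+1}$ with
$\ord z\leq j$ and $G(z)\equiv0\pmod{\pi^{P_0(j)}}$ represents a point of
$X(L_\Omega)$. For such $z$, Lemma \ref{lem-descent}(ii) shows that the
relation $z\approx y$ is unaffected by enlarging $\Omega$.
\end{notat}

\subsection{Dimensions of the spaces of approximate solutions}

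\mni
Let $F_1,\dots,F_c$ define a smooth Fano weighted complete intersection, and
scale them to have coefficients in $\OO$. Put $d=\sum d_i$ and
$w=\sum w_\nu$, so that $d<w$. Write
$\lambda*z=(\lambda^{w_\nu}z_\nu)_\nu$. The \emph{depth} of
$z\in\OO_\Omega^{N+1}$ is the supremum of the integers $j$ such that
$\ord z_\nu\geq w_\nu j$ for all $\nu$.

\mni
Let $V_P$ be the affine $k$-space with coordinates $a_{\nu,n}$, for
$0\leq\nu\leq N$ and $0\leq n<wP$. We identify a geometric point of $V_P$
with the vector whose coordinates are $z_\nu=\sum_{n<wP}[a_{\nu,n}]\pi^n$.
Define
$$
Z_P=\{z\in V_P:\ F_i(z)\equiv0 \pmod{\pi^{d_iP}}\ \text{ for }i=1,\dots,c\}.
$$
Each digit of $F_i(z)$ becomes a polynomial in the $a_{\nu,n}$ after it is
raised to a power of $p$. So $Z_P$ is the zero set of $dP$ polynomials. For
$P'\geq P$, the set $Z_{P'}$ is the zero set of $d(P'-P)$ polynomials in the
inverse image of $Z_P$ under the truncation map $V_{P'}\to V_P$.

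\begin{prop} \label{prop-dim}
There is a constant $C$ such that, for all $0\leq j\leq P$, the points of
$Z_P$ of depth at least $j$ form a subset of codimension at least $dP+j-C$
in $V_P$.
\end{prop}

\begin{proof}
We first show that, for every $Q\geq1$, the points of depth $0$ in $Z_Q$
have codimension at least $dQ-C$ in $V_Q$.

\mni
By the Nullstellensatz, the ideal generated over $\OO$ by the $F_i$ and by
the $c\times c$ minors of their Jacobian matrix contains a power of each
$\pi x_\nu$. Hence there is an integer $t$ such that, whenever $z$ has depth
$0$ and $F(z)\equiv0\pmod{\pi^{t+1}}$, some minor has order at most $t$ at
$z$. Put $C=dt+c(t+1)+t$. There is nothing to prove if $Q\leq t$, so let
$Q>t$.

\mni
It suffices to treat the locus where one fixed minor has order at most $t$.
Consider the projection of $V_Q$ which forgets the digits of index greater
than $t$ in the $c$ variables of this minor. We bound the codimension of our
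locus in each fiber. Let $a$ be a point of the locus, and let $J$ be the
$c\times c$ matrix of the minor at $a$. The fiber through $a$ consists of
the truncations of the vectors $a+\pi^{t+1}\xi$, where
$\xi\in\OO_\Omega^c$ occupies the chosen variables. Since $\pi^tJ^{-1}$ is
integral, Taylor's formula gives
$$
F(a+\pi^{t+1}\xi)=F(a)+\pi^{t+1}J\,\theta(\xi),\qquad
\theta(\xi)=\xi+\pi\,\theta_1(\xi),
$$
where $\theta_1$ is a polynomial map over $\OO_\Omega$. Each digit of
$\theta(\xi)$ is the corresponding digit of $\xi$ plus a function of digits
of smaller index. So $\theta$ induces a homeomorphism of each space of
truncated digits.

\mni
Let $\Lambda=\bigoplus_i\pi^{d_iQ}\OO_\Omega$. As $F(a)\in\Lambda$, the
equations of $Z_Q$ on the fiber say that $\theta(\xi)$ lies in the kernel of
$$
\pi^{t+1}J:\OO_\Omega^c\to\OO_\Omega^c/\Lambda.
$$
This kernel has colength at least $dQ-c(t+1)-t$. By the theory of elementary
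divisors, a submodule of colength $\ell$ has codimension $\ell$ in the space
of digits. This proves the bound for depth $0$.

\mni
Now let $0\leq i<P$. The vectors of depth at least $i$ form a linear
subspace of codimension $wi$ in $V_P$. Writing them as $z=\pi^i*z'$ and
truncating $z'$ gives a coordinate projection from this subspace onto
$V_{P-i}$. By homogeneity, $z$ is a point of $Z_P$ of depth exactly $i$ if
and only if its image is a point of $Z_{P-i}$ of depth $0$. So these points
have codimension at least
$$
wi+d(P-i)-C\geq dP+i-C.
$$
Finally, the vectors of depth at least $P$ have codimension $wP\geq dP+P$.
\end{proof}


\section{Deforming analytic discs} \label{sec-discs}

\mni
Let $r_1<r_2$ be rational powers of $|\pi|$. Let $\mathcal{D}$ be the
$L$-algebra of analytic functions on the disc $|u|\leq r_2$, and let
$\mathcal{A}$ be that of the annulus $r_1\leq|u|\leq r_2$. Both are Banach
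algebras and principal ideal domains.

\mni
We use the inverse function theorem in the following form. Let $\mathcal{R}$
be $L$, $\mathcal{D}$ or $\mathcal{A}$, and let $\sigma$ be a section of a
smooth quasi-projective $\mathcal{R}$-scheme $Y$. Since projective
$\mathcal{R}$-modules are free, $\sigma$ has an affine neighborhood carrying
functions $\xi=(\xi_i)$ which vanish on $\sigma$ and form a basis of its
conormal module. We call these \emph{coordinates along $\sigma$}. The map
$\xi$ is \'etale along $\sigma$. So it has a unique formal inverse
$a\mapsto\sigma_a$ with $\sigma_0=\sigma$. This inverse is given by power
series over $\mathcal{R}$ which converge for small $a$.

\begin{prop} \label{prop-patch}
Let $z\in X(\mathcal{D})$ and $y\in X(L)$. Suppose that some
$\gamma\in H(\mathcal{A})$ satisfies $\ev(\gamma)=(z,y)$. Then there is an
$L$-morphism $f:\PP^1\to X$ with $f(0)=z(0)$ and $f(\infty)=y$.
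\end{prop}

\begin{proof}
Let $n=\dim X$. Choose coordinates $\xi$ along $z$ and $\eta$ along $y$,
with inverses $a\mapsto z_a$ and $c\mapsto y_c$. Because $\ev$ is smooth,
the $2n$ functions $\xi\circ\ev_0$ and $\eta\circ\ev_\infty$ are part of a
system of coordinates along $\gamma$. Setting the other coordinates equal to
zero gives a convergent family of curves $\gamma_b$ over $\mathcal{A}$, with
parameter $b=(b',b'')$, such that
$$
\gamma_b(0)=z_{b'},\qquad\gamma_b(\infty)=y_{b''}.
$$
Expand the universal curve near $0$ and near $\infty$. For some
$\varepsilon>0$ we obtain identities
\begin{equation} \label{eq-ends}
\gamma_b(\tau)=z_{\,b'+E_1(b,\tau)},\qquad
\gamma_b(1/\tau)=y_{\,b''+E_2(b,\tau)}
\qquad(|b|,|\tau|\leq\varepsilon).
\end{equation}
Here $E_1$ and $E_2$ are vectors of power series over $\mathcal{A}$ which
converge on this polydisc and vanish at $\tau=0$. Being divisible by $\tau$,
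they satisfy
\begin{equation} \label{eq-lip}
|E_i(b,\tau)|\leq C_1|\tau|,\qquad
|E_i(b,\tau)-E_i(\tilde b,\tau)|\leq C_1|\tau|\,|b-\tilde b|
\end{equation}
for some constant $C_1$.

\mni
Choose $0<\delta\leq\varepsilon$ with $C_1\delta<\min\{1,\varepsilon\}$.
Since $r_1<r_2$, there is a monomial $\tau(u)=\pi^eu^q$, with
$e\in\mathbb{Z}$ and $q>0$, such that $|\tau(u)|\leq\delta$ on the circle
$|u|=r_1$ and $|1/\tau(u)|\leq\delta$ on the circle $|u|=r_2$. For
$b\in\mathcal{A}^{2n}$ of norm at most $\varepsilon$, put
$$
\varphi_1(b)=E_1(b(u),\tau(u))\ \text{ on }|u|=r_1,\qquad
\varphi_2(b)=E_2(b(u),1/\tau(u))\ \text{ on }|u|=r_2.
$$
These are vectors of Laurent series in $u$. Split them according to the
exponent of $u$:
$$
\varphi_1=\varphi_1^{\leq0}+\varphi_1^{>0},\qquad
\varphi_2=\varphi_2^{\geq0}+\varphi_2^{<0}.
$$
The parts $\varphi_1^{\leq0}$ and $\varphi_2^{\geq0}$ converge on the whole
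annulus. The part $\varphi_1^{>0}$ converges on $|u|\leq r_1$ and vanishes
at $0$. The part $\varphi_2^{<0}$ converges on $|u|\geq r_2$ and vanishes at
$\infty$. On its domain, each part has norm at most the norm of $\varphi_i$
on its circle.

\mni
By \eqref{eq-lip}, the map
$$
b\longmapsto\bigl(-\varphi_1(b)^{\leq0},\ -\varphi_2(b)^{\geq0}\bigr)
$$
is a contraction of the ball of radius $\varepsilon$ in $\mathcal{A}^{2n}$.
Let $b$ be its fixed point, and put $a=\varphi_1(b)^{>0}$ and
$c=\varphi_2(b)^{<0}$. Then $a=b'+\varphi_1(b)$ on the first circle, and
$c=b''+\varphi_2(b)$ on the second. By \eqref{eq-ends}, the three analytic
maps
$$
z_{a(u)}\ \text{ on }|u|\leq r_1,\qquad
\gamma_{b(u)}(\tau(u))\ \text{ on }r_1\leq|u|\leq r_2,\qquad
y_{c(u)}\ \text{ on }|u|\geq r_2
$$
agree on the two circles. They glue to a rigid analytic morphism from
$\PP^1$ to $X$, which is algebraic by GAGA. Since $a(0)=0$ and
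$c(\infty)=0$, it sends $0$ to $z(0)$ and $\infty$ to $y$.
\end{proof}


\section{Proofs of the main theorems} \label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-spec}]
Let $\EE_n^\dagger$ be the ring of Laurent series in $u^{1/p^n}$ over $L$
which have bounded coefficients and converge on some annulus $r\leq|u|<1$.
This is a henselian discretely valued field for the $\pi$-adic valuation;
see \cite[Lemma 15.1.3]{Ked}, whose proof does not depend on the
characteristic. The union of the $\EE_n^\dagger$ is henselian, contains
$\Frac A$, and has completion $\EE$.

\mni
By Lemma \ref{lem-descent}(i) and Theorem \ref{thm-K}, for some $n$ there is
$\gamma\in H(\EE_n^\dagger)$ with $\ev(\gamma)=(z,y)$. Taking $u^{1/p^n}$ as
the new variable does not change $z(0)$, so assume $n=0$. Since $H$ is
locally of finite type, $\gamma$ is defined by finitely many series. These
converge on a common annulus $r\leq|u|<1$. Choose $r\leq r_1<r_2<1$ as in
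Section \ref{sec-discs}. Then $\gamma$ gives a point of $H(\mathcal{A})$.
Since $\mathcal{D}$ is a principal ideal domain containing $A$, the point
$z$ extends to a point of $X(\mathcal{D})$. Now apply Proposition
\ref{prop-patch}.
\end{proof}

\mni
Theorem \ref{thm-spec} and Proposition \ref{prop-lift} together show that
the relation $z\approx y$ is preserved by specialization, even when the
order of $z$ jumps.

\begin{lem} \label{lem-closed}
Let $L$, $X$ and $G$ be as in Section \ref{sec-approx}, and let $y\in X(L)$.
Let $W$ be an integral affine $k$-variety, let $R$ be the perfection of its
coordinate ring, and let $z\in\OO_R^{m+1}$ satisfy
$G(z)\equiv0\pmod{\pi^{P_0(j)}}$. Suppose that $z_\eta\approx y$ at a
geometric generic point $\eta$ of $W$. Then $z_\omega\approx y$ at every
geometric point $\omega$ of $W$ with $\ord z_\omega\leq j$.
\end{lem}

\begin{proof}
By the observation in Notation \ref{notat-P0}, we may enlarge the
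algebraically closed field $k$. So assume that $\omega$ is a $k$-point.
Dominate its local ring by a discrete valuation ring, complete, and enlarge
$k$ again. This gives a $k$-morphism $\Spec k[[s]]\to W$ which sends the
closed point to $\omega$, and whose generic point lies over the generic
point of the original variety. Replace $R$ by the perfection of $k[[s]]$,
with fraction field $\kappa$. Then $z\approx y$ over $\overline\kappa$.

\mni
The $\pi$-adic completion of $\bigcup_n\OO[[u^{1/p^n}]]$ has no
$\pi$-torsion, and it reduces to $R$ under $u\mapsto s$. So it is isomorphic
to $\OO_R$, and $\EE$ is isomorphic to $L_\kappa$. After replacing $s$ by
some $s^{1/p^n}$, the vector $z$ is therefore congruent modulo
$\pi^{P_0(j)}$ to a vector in $A^{m+1}$. By Proposition \ref{prop-lift}
there is $\tilde z\in A^{m+1}$ with
$$
G(\tilde z)=0,\qquad\tilde z\equiv z\pmod{\pi^{j+M}}.
$$
Over $\kappa$ the order of $z$ is at most $j$. So $z$ represents the point
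of $X(L_\kappa)$ defined by $\tilde z$, and this point is $R$-equivalent to
$y$ over $L_{\overline\kappa}$.

\mni
The field $L_{\overline\kappa}$ is the completion of the henselian field
$\bigcup L_{\kappa'}$, where $\kappa'$ runs over the finite extensions of
$\kappa$. By Lemma \ref{lem-descent}(i), $\tilde z$ is $R$-equivalent to $y$
over some $L_{\kappa'}$. The field $\kappa'$ is the perfect closure of a
field $k((s'))$ with $k[[s]]\subset k[[s']]$.

\mni
Repeat the construction of $\tilde z$ with $s'$ in place of $s$. This gives
an exact solution $\tilde z'$ over a new ring $\OO[[u']]$, whose associated
field $\EE$ is $L_{\kappa'}$. Both $\tilde z$ and $\tilde z'$ are congruent
to $z$ modulo $\pi^{j+M}$. By Lemma \ref{lem-uniform}, $\tilde z'$ is also
$R$-equivalent to $y$ over $L_{\kappa'}$. By Theorem \ref{thm-spec}, the
point $\tilde z'(0)$ is $R$-equivalent to $y$. This point is represented by
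$z_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-descent}(i) and the result of \cite{BLR} used in its
proof, we may assume that $L$ is complete. Choose a common multiple $\mu$ of
the weights such that the monomials $\Phi=(\Phi_0,\dots,\Phi_m)$ of weighted
degree $\mu$ embed $X$ in $\PP^m$. Let $M$, $G$ and $P_0$ refer to this
embedding.

\mni
The cone $Z$ is a generically smooth complete intersection, so it is
reduced. After multiplying the $G_i$ by a power of $\pi$, we may therefore
assume that each $G_i(\Phi)$ lies in the ideal generated over $\OO$ by
$F_1,\dots,F_c$. Then
$$
G(\Phi(z))\equiv0\pmod{\pi^P}\qquad\text{for }z\in Z_P.
$$
Also, if $z$ has depth at most $j$, then one of the monomials
$z_\nu^{\mu/w_\nu}$ shows that $\ord\Phi(z)\leq\mu(j+1)$.

\mni
The set $Z_P$ contains $0$, so it has a component of codimension at most
$dP$. For $P>C$, Proposition \ref{prop-dim} gives a $k$-point $z$ of this
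component of depth at most $C$. For large $P$, the vector $\Phi(z)$
represents a point of $X(L)$. Thus $X(L)$ is nonempty.

\mni
Now let $x,y\in X(L)$. By Hilbert's Theorem 90 and scaling, they lift to
nonzero solutions $\hat x,\hat y\in\OO^{N+1}$ of $F=0$. Put
$$
M_1=\ord\Phi(\hat y)+M,\qquad \beta=(N+1)M_1,\qquad j_0=\beta+C.
$$
Fix an integer $P$ with
$$
P\geq M_1,\qquad P>j_0,\qquad P\geq P_0(\mu(j_0+1)).
$$

\begin{claim} \label{claim-cone}
There is an irreducible closed subset $Y\subset Z_P$, of codimension at most
$dP+\beta$ in $V_P$, which contains $0$ and satisfies $\Phi(z)\approx y$ for
every geometric point $z\in Y$ of depth at most $j_0$.
\end{claim}

\mni
Let $\Gm$ act on $V_P$ by $z\mapsto[\lambda]*z$. This multiplies every digit
of $z_\nu$ by $\lambda^{w_\nu}$, and it preserves $Z_P$. Let $T$ be the set
of $z\in V_P$ which are congruent modulo $\pi^{M_1}$ to $[\lambda]*\hat y$
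for some $\lambda\neq0$. It is the inverse image of an orbit under a
coordinate projection onto $\mathbb{A}^\beta$. So $T$ is irreducible,
locally closed, and of codimension at most $\beta$. For $z\in T$ we have
$\Phi(z)\equiv[\lambda]^\mu\Phi(\hat y)\pmod{\pi^{M_1}}$, so $\Phi(z)$
represents $y$.

\mni
Let $Y$ be an irreducible component of $\overline T\cap Z_P$ through the
truncation of $\hat y$. By Krull's theorem its codimension is at most
$dP+\beta$. As $\Gm$ is connected, it preserves $Y$. As the weights are
positive and $Y$ is closed, $Y$ contains $0$. Finally, $Y$ meets $T$, so its
generic point lies in $T$. Lemma \ref{lem-closed}, applied to $\Phi(z)$ over
$Y$ with $j=\mu(j_0+1)$, now proves Claim \ref{claim-cone}.

\mni
Put $\zeta=\pi^{wP}*\hat x$. This is an exact solution of $F=0$ whose
truncation in $V_P$ is $0$. Fix $P'\geq P$ with
$P'\geq P_0(\ord\Phi(\zeta))$, and let $\zeta'$ be the truncation of $\zeta$
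in $V_{P'}$. Then $\zeta'\in Z_{P'}$, the vector $\Phi(\zeta')$ has the same
order as $\Phi(\zeta)$, and it represents $x$.

\begin{claim} \label{claim-family}
There is an irreducible closed subset $W\subset Z_{P'}$ which contains
$\zeta'$ and whose geometric generic point $\eta$ satisfies
$\Phi(\eta)\approx y$.
\end{claim}

\mni
The inverse image $Y'$ of $Y$ in $V_{P'}$ is irreducible of codimension at
most $dP+\beta$. It contains $\zeta'$ because $Y$ contains $0$. Since
$Y\subset Z_P$, the set $Y'\cap Z_{P'}$ is cut out in $Y'$ by $d(P'-P)$
equations. Let $W$ be an irreducible component of it through $\zeta'$. By
Krull's theorem, $W$ has codimension at most $dP'+\beta$ in $V_{P'}$.

\mni
By Proposition \ref{prop-dim}, the points of $Z_{P'}$ of depth at least
$j_0+1$ have codimension at least
$$
dP'+j_0+1-C=dP'+\beta+1.
$$
Therefore $\eta$ has depth at most $j_0$. Let $\bar\eta$ be its truncation
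in $V_P$. This is a geometric point of $Y$, and it has the same depth as
$\eta$ because $P>j_0$. By Claim \ref{claim-cone}, $\Phi(\bar\eta)\approx
y$. The vectors $\Phi(\eta)$ and $\Phi(\bar\eta)$ are congruent modulo
$\pi^P$, and $P\geq\mu(j_0+1)+M$. Hence $\Phi(\eta)\approx y$, which proves
Claim \ref{claim-family}.

\mni
Apply Lemma \ref{lem-closed} to $\Phi(z)$ over $W$, with
$j=\ord\Phi(\zeta)$. It gives $\Phi(\zeta')\approx y$. Since $\Phi(\zeta')$
represents $x$, the points $x$ and $y$ are $R$-equivalent over $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-chow}]
Every finite extension of $L$ is again as in Notation \ref{notat-field}. The
equations of $X$, together with any finite set of points, are defined over
such an extension. So Theorem \ref{thm-main} shows that $X$ has exactly one
$R$-equivalence class over $L'$ and over each finite extension of $L'$. The
first assertion now follows from Theorem \ref{thm-K}.

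\mni
Fix $y\in X(L')$, and let $x$ be a closed point of $X$ with residue field
$L''$. Over $L''$, the tautological point above $x$ is $R$-equivalent to
$y$. Pushing forward gives $[x]=[L'':L']\cdot[y]$ in $\mathrm{CH}_0(X)$.
Hence the degree map is an isomorphism.

\mni
A del Pezzo surface is geometrically rational, hence separably rationally
connected. In degrees $4$, $3$, $2$ and $1$, its anticanonical ring presents
it as an intersection of two quadrics in $\PP^4$, a cubic in $\PP^3$, a
quartic in $\PP(1,1,1,2)$ or a sextic in $\PP(1,1,2,3)$,
\cite[III.3.5]{K96}. The punctured cone is the $\Gm$-torsor of the canonical
bundle, so Definition \ref{defn-wci} is satisfied.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-local}]
The set $X(K)/R$ is finite by \cite{K99}. By Theorem \ref{thm-main}, a set
of representatives can be joined by finitely many rational curves over the
maximal unramified extension of $K$. These curves are defined over a finite
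subextension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-converse}]
Let $\OO=\widehat\OO_{B,b}$, embed $\mathcal{X}_\OO$ in $\PP^m_\OO$, and
take $M$ from Lemma \ref{lem-uniform} for its generic fiber $X$. The
deformation in the hypothesis is a closed subscheme $\mathcal{C}$, flat over
a discrete valuation ring with coefficient field $k$. Embed this ring in its
completion $k[[u]]$. The generic fiber of $\mathcal{C}$ is a section, which
defines a point $z\in\mathcal{X}(A[1/u])$ congruent to $y$ modulo $\pi^n$.
By Lemma \ref{lem-uniform}, $z$ is $R$-equivalent to $y$ over $\EE$.

\mni
Since $\mathcal{C}$ is closed, $z(0)$ lies on its special fiber, the
comb-like curve. Over the generic point of $B$ this curve is just the handle
$s$. So $z(0)=s$ in $X(L)$, and Theorem \ref{thm-spec} applies.
\end{proof}


\end{document}
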